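\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Real-analytic realizations on the torus\\ by shears and Baire category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give short proofs of the theorems of Banerjee and Kunde on non-standard real-analytic realizations of circle rotations and toral translations, and on minimal real-analytic diffeomorphisms with a prescribed number of ergodic measures. The conjugations are shears and toral automorphisms, and no partitions or convergence estimates are needed. The proofs also give more: every irrational rotation of the circle, Diophantine or not, is metrically isomorphic to an area preserving real-analytic diffeomorphism of $\T^2$.
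\end{abstract}

\tableofcontents

\section{Introduction}

Which measure preserving systems occur as volume preserving diffeomorphisms, and on which manifolds? A principal source of examples is the approximation by conjugation (AbC) method of Anosov and Katok \cite{AK}, surveyed in \cite{FK}. It starts from a circle action $\phi^t$ and produces limits of conjugates $H_n\phi^{\alpha_n}H_n^{-1}$. Traditionally $\alpha_n$ is rational, $H_{n+1}$ differs from $H_n$ by a map commuting with $\phi^{\alpha_n}$, and $\alpha_{n+1}$ is extremely close to $\alpha_n$.

In the real-analytic category the complex domains of these conjugates must be kept from shrinking. On tori this can be done by conjugating with entire maps, as in \cite{S,Ba}. Banerjee and Kunde \cite{BK} made a general scheme of this. They realize permutations of rectangles by ``block-slide'' maps, approximate these by entire diffeomorphisms, and follow the errors through sequences of partitions.

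Here we reprove the four main theorems stated in the introduction of \cite{BK}, as Theorems \ref{A}--\ref{D} below. We keep the entire conjugations and dispense with the permutations, the partitions and the estimates. No result of \cite{AK} or \cite{BK} is used. Apart from basic facts, we need only Baire's theorem and approximation by trigonometric polynomials.

We write $\mu$ for Lebesgue measure on any torus and $R_v$ for the translation by $v$. The space $\Diff^\omega_\rho(\T^d,\mu)$ of $\mu$-preserving diffeomorphisms analytic in a strip of width $\rho$ is recalled in Section \ref{sec:top}. We put $\Diff^\omega_\infty(\T^d,\mu)=\bigcap_{\rho>0}\Diff^\omega_\rho(\T^d,\mu)$, so each example below works for all $\rho$ at once.

We begin with rotations of the circle. Anosov and Katok realized some Liouville rotations smoothly in higher dimensions, and Fayad, Saprykina and Windsor \cite{FSW} realized all of them. Banerjee \cite{Ba} obtained the first such real-analytic examples on $\T^2$. The theorem of \cite{BK} covers those irrational $\alpha$ which, for every $k$, have a rational approximation with $|\alpha-p/q|<\exp(-\exp(k^q))$. Our proof needs no arithmetic condition.

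\begin{maintheorem}\label{A}
For every irrational $\alpha$ there is a uniquely ergodic $T\in\Diff^\omega_\infty(\T^2,\mu)$ which is metrically isomorphic to the rotation $R_\alpha$ of the circle. The isomorphism is given by a continuous map $\T^2\to\T$.
\end{maintheorem}

Whether a Diophantine rotation has even a $C^\infty$ realization on a manifold other than the circle is listed as an open question in \cite{FSW}; see also \cite{FK,Be2}. Theorem \ref{A} answers it, and we know of no earlier answer.

The reason for Theorem \ref{A} is the following. The twist $(x,y)\mapsto(x,y+qx)$ conjugates $R_{(\alpha,0)}$ to $R_{(\alpha,q\alpha)}$, and the two translations are close whenever $q\alpha$ is close to an integer. A horizontal shear commutes with $R_{(\alpha,0)}$, so it can be added to the conjugation at no cost, however large its derivatives are. One shear followed by the twist sends most points $(x,y)$ close to $(x,qx)$. The rotating coordinate $x$ then nearly determines the image point.

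The use of resonant translations in place of periodic ones comes from the theory of quasi-periodic cocycles. It is the basis of Karaliolios's fibered Anosov--Katok construction, described in \cite{KXZ}. Continuous circle factors of AbC diffeomorphisms of $\T^2$ appear in \cite{BCJ,HJ}. In the skew products of \cite{HJ} the factor map is a metric isomorphism, but for a singular invariant measure.

Next we turn to translations of $\T^h$. Some of them were realized smoothly in \cite[Section 6]{AK}, and Benhenda \cite{Be1} showed that one coordinate can be any Liouville number. The real-analytic theorem of \cite{BK} rests on that section of \cite{AK}. We prove it directly, and obtain in addition unique ergodicity and one arbitrary irrational coordinate.

\begin{maintheorem}\label{B}
Let $h\ge1$ and $d\ge2$, and let $\alpha$ be irrational. There are an ergodic translation $R_\beta$ of $\T^h$ with $\beta_1=\alpha$ and a uniquely ergodic $T\in\Diff^\omega_\infty(\T^d,\mu)$ which is metrically isomorphic to $R_\beta$.
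\end{maintheorem}

The characters of $\T^h$ form a basis of eigenfunctions of $R_\beta$. So Theorem \ref{B} immediately gives the next statement.

\begin{maintheorem}\label{C}
For all $h\ge1$ and $d\ge2$ there is an ergodic $T\in\Diff^\omega_\infty(\T^d,\mu)$ with discrete spectrum whose group of eigenvalues is freely generated by $h$ elements.
\end{maintheorem}

The last theorem concerns minimality without unique ergodicity. Furstenberg's analytic examples \cite{Fu} have uncountably many ergodic measures. Windsor \cite{Win} prescribed any finite number in the smooth category, and \cite{BK} did so in the analytic one.

\begin{maintheorem}\label{D}
For every $r\ge1$ there is a minimal $T\in\Diff^\omega_\infty(\T^2,\mu)$ with exactly $r$ ergodic invariant probability measures, each absolutely continuous with respect to $\mu$.
\end{maintheorem}

We obtain $T$ as a measurably trivial $r$-fold cover of a uniquely ergodic map. Group extensions that are trivial measurably but not topologically are a classical device \cite{Fu,V}. With this device the count of measures takes a few lines, and minimality follows from the connectedness of the torus.

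All three constructions are Baire category arguments in the closure of a family of conjugates, in the manner of Fathi and Herman \cite{FH}. For Theorem \ref{B} we also borrow the idea of Burton and Rothstein of finding an isomorphism as a generic joining; see \cite{QS} for an account.

\section{Preliminaries}

Let $\T^m=\R^m/\Z^m$, and let $|z|$ be the Euclidean distance from $z\in\T^m$ to $0$. We write points as $(x,y)\in\T\times\T^{m-1}$ and put $e_1=(1,0,\dots,0)$ and $\phi^t=R_{te_1}$. Integrals over tori with no measure indicated are taken with respect to $\mu$.

\subsection{Entire diffeomorphisms of the torus}\label{sec:top}

A $\mu$-preserving diffeomorphism $T$ belongs to $\Diff^\omega_\rho(\T^d,\mu)$ if $T$ and $T^{-1}$ have lifts of the form $\mathrm{id}+f$, where $f$ is $\Z^d$-periodic and has a bounded holomorphic extension to $\{\max_i|\operatorname{Im}z_i|<\rho\}$.

Let $\G_m$ be the group of biholomorphisms of $\C^m/\Z^m$ which preserve $\T^m$ and the measure $\mu$ on it. It contains the translations $R_v$ and the automorphisms of $\T^m$. It also contains the shears $(x,y)\mapsto(x+\theta(y),y)$, where $\theta$ is a real trigonometric polynomial. We give $\G_m$ the topology of uniform convergence on compact sets of maps and their inverses. The usual metric for this topology is complete, because locally uniform limits respect holomorphy and composition.

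For fixed $H\in\G_m$, uniform continuity on compact sets shows that
\begin{equation}\label{cont}
v\longmapsto HR_vH^{-1}\quad\text{is continuous from $\T^m$ to $\G_m$.}
\end{equation}
This is the only fact about analytic convergence that we use.

The map $H$ need not be homotopic to the identity. However, $HR_vH^{-1}$ always is, and hence so is any limit $T\in\G_m$ of such conjugates. The lifts of $T^{\pm1}$ then differ from the identity by periodic entire maps, which are bounded on every strip. Thus \emph{every limit in $\G_m$ of conjugates of translations lies in $\Diff^\omega_\infty(\T^m,\mu)$}.

\subsection{The sawtooth function and its approximations}

Let $\{t\}=t-\lfloor t\rfloor$, and let $s_j$ be the $j$-th Fej\'er mean of this $1$-periodic function. Then $s_j$ is a real trigonometric polynomial, and by Fej\'er's theorem
\begin{equation}\label{fejer}
0\le s_j\le1,\qquad s_j(t)\to\{t\}\quad\text{locally uniformly on }\R\setminus\Z .
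\end{equation}

\subsection{The AbC method as a category argument}

In each construction we specify a nonempty set of \emph{models} in a complete metric space, and denote its closure by $X$. The properties we want are expressed by the vanishing of countably many functions on $X$.

\begin{lemma}\label{baire}
Let $\Delta_1,\Delta_2,\ldots\colon X\to[0,\infty)$ be upper semicontinuous. Suppose that for all $i$ and all $\e>0$, every model lies in the closure of $\{\Delta_i<\e\}$. Then all the $\Delta_i$ vanish at some point of $X$.
\end{lemma}

\begin{proof}
The sets $\{\Delta_i<1/n\}$ are open and dense in $X$. Apply Baire's theorem.
\end{proof}

Each of our functions is an infimum of continuous functions, and is therefore upper semicontinuous. Invariant measures are controlled by
\[
U_f(T)=\inf_{n\ge1}\Big\|\frac1n\sum_{k=0}^{n-1}f\circ T^k-\int f\Big\|_\infty ,\qquad f\in C(\T^d).
\]

\begin{lemma}\label{ue}
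\begin{enumerate}
\item[(a)] If $U_f(T)=0$, then $\int f\,d\nu=\int f\,d\mu$ for every $T$-invariant probability measure $\nu$.
\item[(b)] If $\alpha$ is irrational and $H\in\G_d$, then
\[
U_f(H\phi^\alpha H^{-1})\le\sup_y\Big|\int_\T f(H(x,y))\,dx-\int f\Big| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), integrate the Birkhoff averages with respect to $\nu$. For (b), the Birkhoff averages of a continuous function $\psi$ under $\phi^\alpha$ converge uniformly to $\int_\T\psi(x,y)\,dx$. Indeed, this holds for characters, and these span a dense subspace. Take $\psi=f\circ H$.
\end{proof}

Isomorphisms are detected by the next lemma.

\begin{lemma}\label{graph}
Let $Z$ and $W$ be measurable maps from a probability space to two tori. If the infimum of $\int|Z-F(W)|$ over continuous maps $F$ is zero, then $Z=F(W)$ almost everywhere for some Borel map $F$.
\end{lemma}

\begin{proof}
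Choose $F_n$ with $\int|Z-F_n(W)|<2^{-n}$. Then $F_n(W)\to Z$ almost everywhere. Let $F=\lim F_n$ where the limit exists, and $F=0$ elsewhere.
\end{proof}

\section{Analytic realization of all irrational rotations of the circle}

In this section we prove Theorem \ref{A}. Fix an irrational $\alpha$.

\subsection{The conjugation map}

Choose integers $q_j\to\infty$ with $q_j\alpha\to0$ in $\T$. Let $g_j\in\G_2$ be the shear $(x,y)\mapsto(x-s_j(y)/q_j,\,y)$ followed by the twist $(x,y)\mapsto(x,\,y+q_jx)$. That is,
\begin{equation}\label{g}
g_j(x,y)=(x,q_jx)+\Big(-\frac{s_j(y)}{q_j},\ y-s_j(y)\Big).
\end{equation}
The second summand does not depend on $x$, so $g_j\phi^\alpha g_j^{-1}=R_{(\alpha,q_j\alpha)}$. By \eqref{fejer}, this summand tends to $0$ in $\T^2$ for every $y\ne0$.

\subsection{Proof of the isomorphism}

For $H\in\G_2$ let $\pi_H\colon\T^2\to\T$ be the first coordinate of $H^{-1}$. The models are the pairs
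\[
(H\phi^\alpha H^{-1},\ \pi_H)\in\G_2\times C(\T^2,\T),
\]
where the second factor has the uniform metric. Every $(T,\pi)$ in their closure $X$ satisfies
\begin{equation}\label{factor}
\pi\circ T=R_\alpha\circ\pi,\qquad\pi_*\mu=\mu ,
\end{equation}
since these are closed conditions which hold for models. We apply Lemma \ref{baire} to the functions $U_f(T)$, with $f$ in a countable dense subset of $C(\T^2)$, and to
\[
I(\pi)=\inf_{F\in C(\T,\T^2)}\int|z-F(\pi(z))|\,dz .
\]
Given $H$, put $H_j=Hg_j$ and $T_j=H_j\phi^\alpha H_j^{-1}$. We check that the models $(T_j,\pi_{H_j})$ converge to the model of $H$, and that $I$ and $U_f$ tend to $0$ along them.

\begin{enumerate}
\item By \eqref{cont}, $T_j=HR_{(\alpha,q_j\alpha)}H^{-1}\to H\phi^\alpha H^{-1}$.

\item At $z=H_j(x,y)$ we have $\pi_{H_j}(z)=x$ and $\pi_H(z)=x-s_j(y)/q_j$. Hence $\pi_{H_j}\to\pi_H$ uniformly.

\item Take $F(x)=H(x,q_jx)$ and substitute $z=H_j(x,y)$. By \eqref{g}, uniform continuity of $H$ and bounded convergence,
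\[
I(\pi_{H_j})\le\iint\big|H(g_j(x,y))-H(x,q_jx)\big|\,dx\,dy\longrightarrow0 .
\]

\item The map $g_j$ sends horizontal circles to circles $x\mapsto z+(x,q_jx)$. The average of a continuous function $\psi$ over such a circle tends to $\int\psi$ uniformly in $z$, as one sees on characters. Taking $\psi=f\circ H$ in this statement, we get $U_f(T_j)\to0$ from Lemma \ref{ue}(b).
\end{enumerate}

So there is $(T,\pi)\in X$ at which $I$ and all the chosen $U_f$ vanish. By Lemma \ref{ue}(a), $T$ is uniquely ergodic. By Lemma \ref{graph}, there is a Borel map $F$ with $F\circ\pi=\mathrm{id}$ almost everywhere. Together with \eqref{factor}, this says that $\pi$ is a metric isomorphism from $T$ to $R_\alpha$. Theorem \ref{A} is proved.\qed

\section{Analytic realization of ergodic translations of the torus}

We now prove Theorem \ref{B}. Fix $h\ge1$, $d\ge2$ and an irrational $\alpha$. The argument is that of the previous section, with a joining in place of the factor map.

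\subsection{Dense circles and thin charts}

Call $\gamma\in\Z^m$ a \emph{direction} if its first coordinate is $1$. Let $\delta(\gamma)$ be the largest distance from a point of $\T^m$ to the circle $\{t\gamma:t\in\T\}$.

\begin{lemma}\label{circles}
For each $m\ge1$ there are directions $\kappa_j\in\Z^m$ such that $\alpha\kappa_j\to\alpha e_1$ in $\T^m$, $\delta(\kappa_j)\to0$, and
\begin{equation}\label{equi}
\int_\T\psi(z+t\kappa_j)\,dt\longrightarrow\int\psi\quad\text{uniformly in $z$, for every $\psi\in C(\T^m)$.}
\end{equation}
\end{lemma}

\begin{proof}
Choose $q_j\ge1$ such that $q_j\alpha$ is within $j^{-m}$ of an integer, and put
\[
\kappa_j=(1,\,jq_j,\,j^2q_j,\,\dots,\,j^{m-1}q_j).
\]
Then $\alpha\kappa_j\to\alpha e_1$. For each nonzero $n\in\Z^m$ we have $n\cdot\kappa_j\ne0$ for all large $j$. This proves \eqref{equi} for characters, and hence for all $\psi$. Applying \eqref{equi} to bump functions supported near $0$ gives $\delta(\kappa_j)\to0$.
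\end{proof}

A \emph{chart along} a direction $\gamma\in\Z^m$ is a map of the form
\begin{equation}\label{chart}
K(x,u)=(x+\theta(u))\gamma+(0,u),\qquad(x,u)\in\T\times\T^{m-1},
\end{equation}
where $\theta$ is a real trigonometric polynomial. It is a shear followed by an automorphism, so $K\in\G_m$, and it satisfies $K\phi^tK^{-1}=R_{t\gamma}$. Its \emph{width} is $\iint|K(x,u)-x\gamma|\,dx\,du$. For example, \eqref{g} is a chart of small width along $(1,q_j)$.

\begin{lemma}\label{thin}
If $\delta(\gamma)<\e$, there is a chart along $\gamma$ of width less than $\e$.
\end{lemma}

\begin{proof}
Let $\theta_0(u)$ be the least $t\in[0,1]$ with $|t\gamma+(0,u)|\le\delta(\gamma)$. This function is lower semicontinuous, hence Borel. The width of \eqref{chart} is at most $\delta(\gamma)+\|\gamma\|\,\|\theta-\theta_0\|_{L^1}$, where $\|\gamma\|$ is the Euclidean length. Take $\theta$ close to $\theta_0$ in $L^1$.
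\end{proof}

\subsection{Approximation of joinings}

Let $\mathcal P$ be the space of probability measures on $\T^d\times\T^h$, with the metric
\[
\dist(\lambda,\lambda')=\sup\Big\{\Big|\int f\,d\lambda-\int f\,d\lambda'\Big|:\ f\text{ is $1$-Lipschitz}\Big\}.
\]
This metric induces the weak$^*$ topology, so $\mathcal P$ is compact. We write $\law(\cdot)$ for the image of Lebesgue measure under a map. If two maps differ by at most $\e$ in the mean, their laws are at distance at most $\e$.

For $H\in\G_d$ and a chart $K$ along a direction $\gamma\in\Z^h$, put
\[
\lambda_{H,K}=\law\big(H(x,y),\,K(x,u)\big),\qquad(x,y,u)\in\T\times\T^{d-1}\times\T^{h-1}.
\]
The models are the triples
\[
(H\phi^\alpha H^{-1},\ \alpha\gamma,\ \lambda_{H,K})\in\G_d\times\T^h\times\mathcal P .
\]
Every $(T,\beta,\lambda)$ in their closure $X$ has the following properties: $\beta_1=\alpha$, both marginals of $\lambda$ are Lebesgue, and $\lambda$ is invariant under $T\times R_\beta$. Indeed, these conditions are closed, and for a model the invariance comes from the substitution $x\mapsto x+\alpha$. Define
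\[
J(\lambda)=\inf_{F,G}\int\big(|z-F(w)|+|w-G(z)|\big)\,d\lambda(z,w),
\]
where $F\colon\T^h\to\T^d$ and $G\colon\T^d\to\T^h$ range over continuous maps.

\begin{proposition}\label{step}
Let $(T,\beta,\lambda)$ be a model and let $\e>0$. There are models $(T_j,\beta_j,\lambda_j)$ such that $T_j\to T$, $\beta_j\to\beta$, $U_f(T_j)\to0$ for every $f\in C(\T^d)$, and
\[
\limsup_j\dist(\lambda_j,\lambda)\le2\e,\qquad\limsup_jJ(\lambda_j)\le\e .
\]
\end{proposition}

\begin{proof}
Let the model be given by $H$ and by a chart $K$ as in \eqref{chart}. Write $y_1$ for the first coordinate of $y$; this is where we use $d\ge2$.

\smallskip
\emph{Step 1: we replace $K$ by a homomorphism.} As $(1,a)$ runs through the directions of Lemma \ref{circles} with $m=h$, the law of $(y_1,y_1a)$ tends to Lebesgue measure on $\T^h$. Hence the law of $(x,y,y_1a)$ tends to that of $(x,y,u)$. We may therefore fix $a\in\Z^{h-1}$ such that $\delta((1,a))<\e$ and such that
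\[
\lambda'=\law\big(H(x,y),\,K(x,y_1a)\big)
\]
satisfies $\dist(\lambda',\lambda)<\e$. Put
\[
S(x,y)=(x-\theta(y_1a),\,y),\qquad\widetilde H=HS,\qquad L(x,y)=x\gamma+(0,y_1a).
\]
The shear $S$ commutes with $\phi^\alpha$, so $T=\widetilde H\phi^\alpha\widetilde H^{-1}$. The map $L\colon\T^d\to\T^h$ is given by an integer matrix with first column $\gamma$. Since $S$ preserves $\mu$, we may substitute $S(x,y)$ for $(x,y)$ in the definition of $\lambda'$. By \eqref{chart} this gives
\begin{equation}\label{lin}
\lambda'=\law\big(\widetilde H(z),\,L(z)\big),\qquad z\in\T^d .
\end{equation}
Every point of $\T^h$ has the form $x\gamma+(0,u)$, and $u$ lies within $\delta((1,a))$ of some $y_1a$. Thus every point of $\T^h$ lies within $\delta((1,a))$ of the image of $L$.

\smallskip
\emph{Step 2: we change the direction.} Take $\kappa_j\in\Z^d$ from Lemma \ref{circles}. By Lemma \ref{thin} there are charts $g_j$ along $\kappa_j$ whose widths tend to $0$. The vector $\gamma_j=L\kappa_j\in\Z^h$ is a direction, and for large $j$
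\[
\delta(\gamma_j)\le\delta((1,a))+\|L\|\,\delta(\kappa_j)<\e .
\]
For these $j$, let $K_j$ be a chart along $\gamma_j$ of width less than $\e$. Let $(T_j,\beta_j,\lambda_j)$ be the model given by $H_j=\widetilde Hg_j$ and $K_j$. Since $\alpha\kappa_j\to\alpha e_1$, we have by \eqref{cont}
\[
T_j=\widetilde HR_{\alpha\kappa_j}\widetilde H^{-1}\to T,\qquad\beta_j=L(\alpha\kappa_j)\to\alpha\gamma=\beta .
\]
The chart $g_j$ sends horizontal circles to circles $t\mapsto z+t\kappa_j$. So Lemma \ref{ue}(b) and \eqref{equi}, applied to $f\circ\widetilde H$, give $U_f(T_j)\to0$.

\smallskip
\emph{Step 3: we estimate the new joining.} Put $Z=g_j(x,y)$ and $W=K_j(x,u)$. Then $Z$ has law $\mu$, and $\lambda_j=\law(\widetilde H(Z),W)$. The bounds on the widths say that
\begin{equation}\label{widths}
\int|Z-x\kappa_j|\to0,\qquad\int|W-x\gamma_j|<\e .
\end{equation}
As $L(x\kappa_j)=x\gamma_j$, it follows that $\int|W-L(Z)|\le\e+o(1)$. By \eqref{lin}, $\dist(\lambda_j,\lambda')\le\e+o(1)$, and so $\dist(\lambda_j,\lambda)\le2\e+o(1)$.

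Finally, $H_j$ and $K_j$ are homeomorphisms, so the formulas
\[
F(K_j(x,u))=\widetilde H(x\kappa_j),\qquad G(H_j(x,y))=x\gamma_j
\]
define continuous maps $F$ and $G$. With this choice, \eqref{widths} and the uniform continuity of $\widetilde H$ give
\[
J(\lambda_j)\le\int|\widetilde H(Z)-\widetilde H(x\kappa_j)|+\int|W-x\gamma_j|\le\e+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of the isomorphism}

By Proposition \ref{step} and Lemma \ref{baire}, there is $(T,\beta,\lambda)\in X$ with $J(\lambda)=0$ and with $U_f(T)=0$ for a dense set of $f\in C(\T^d)$. Then $T$ is uniquely ergodic.

By Lemma \ref{graph} there are Borel maps $F$ and $G$ with $z=F(w)$ and $w=G(z)$ for $\lambda$-almost every $(z,w)$. The marginals of $\lambda$ are Lebesgue, so $F$ and $G$ preserve Lebesgue measure and are inverse to each other almost everywhere. Invariance of $\lambda$ under $T\times R_\beta$ gives $G(Tz)=G(z)+\beta$ almost everywhere. Thus $T$ is metrically isomorphic to $R_\beta$, and $R_\beta$ is ergodic because $T$ is. This proves Theorem \ref{B}, and with it Theorem \ref{C}.\qed

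\section{Minimal diffeomorphisms with finitely many ergodic measures}

For Theorem \ref{D} it is convenient to rescale the second coordinate and work on $M=\T\times(\R/r\Z)$. We transport $\mu$ and the group $\G=\G_2$ to $M$, and put
\[
\sigma(x,y)=(x,y+1),\qquad N=\T\times[0,1).
\]
The strips $N,\sigma N,\dots,\sigma^{r-1}N$ partition $M$.

\subsection{The conjugation map}

We need a map which nearly preserves each strip, but spreads \emph{every} horizontal circle evenly over $M/\sigma$.

\begin{lemma}\label{turn}
Let $\alpha$ be rational and let $0<\eta<1$. There are $g_j\in\G$, commuting with $\sigma$ and $\phi^\alpha$, such that
\begin{enumerate}
\item[(a)] $\limsup_j\mu(g_jN\,\triangle\,N)\le2\eta/r$;
\item[(b)] $\sup_y\big|\int_\T\psi(g_j(x,y))\,dx-\int\psi\,d\mu\big|\to0$ for every $\sigma$-invariant $\psi\in C(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q_j\to\infty$ be multiples of the denominator of $\alpha$. Put $g_j=D_jV_j$, where
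\[
V_j(x,y)=\big(x,\ y+(1-\eta)s_j(q_jx)\big),\qquad D_j(x,y)=(x,y)-s_j(y-q_jx)\cdot\Big(\frac1{q_j},1\Big).
\]
The map $V_j$ is a vertical shear. The map $D_j$ is a shear along the level lines of $y-q_jx$: it has Jacobian $1$, and its inverse is obtained by changing the sign of $s_j$. Both maps belong to $\G$ and commute with $\sigma$ and $\phi^{1/q_j}$.

Write $x=(i+t)/q_j$ with $0\le i<q_j$ and $0<t<1$. The first coordinate of $g_j(x,y)$ is within $1/q_j$ of $i/q_j$. The second coordinate does not depend on $i$, and equals
\[
Y_j(t,y)=y+(1-\eta)s_j(t)-s_j\big(y+(1-\eta)s_j(t)-t\big).
\]
If $y_j\to y$ in $\R$ and $y-\eta t\notin\Z$, then \eqref{fejer} gives
\begin{equation}\label{limit}
Y_j(t,y_j)\longrightarrow y+(1-\eta)t-\{y-\eta t\}=t+\lfloor y-\eta t\rfloor .
\end{equation}

(a) For $\eta<y<1$ the limit in \eqref{limit} is $t\in(0,1)$. By Fatou's lemma, the proportion of $N$ which $g_j$ maps into $N$ has lower limit at least $1-\eta$. Since $g_j$ preserves $\mu$ and $\mu(N)=1/r$, this gives (a).

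(b) By compactness it suffices to consider a convergent sequence $y_j\to y$. Since $\psi$ is uniformly continuous,
\begin{align*}
\int_\T\psi(g_j(x,y_j))\,dx&=\int_0^1\frac1{q_j}\sum_{i=0}^{q_j-1}\psi\Big(\frac i{q_j},Y_j(t,y_j)\Big)\,dt+o(1)\\
&=\int_0^1\!\!\int_\T\psi(x,Y_j(t,y_j))\,dx\,dt+o(1).
\end{align*}
Because $0<\eta<1$, the convergence \eqref{limit} holds for all $t\in(0,1)$ with at most one exception. The function $\psi$ is $1$-periodic in its second variable, so bounded convergence shows that the last integral tends to $\int_0^1\int_\T\psi(x,t)\,dx\,dt=\int\psi\,d\mu$.
\end{proof}

The parameter $\eta$ keeps every circle from staying at the jumps of the sawtooth. It plays the role of the trapping map in \cite{BK}.

\subsection{Construction of the diffeomorphism}

Let $\mathcal B$ be the measure algebra of $(M,\mu)$, which is complete for the metric $\mu(B\triangle B')$. The models are the pairs
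\[
(H\phi^\alpha H^{-1},\ H(N))\in\G\times\mathcal B,
\]
where $H\in\G$ commutes with $\sigma$, and $\alpha\in\T$ is now arbitrary. Every $(T,B)$ in their closure $X$ satisfies the following closed conditions:
\begin{itemize}
\item $T$ commutes with $\sigma$;
\item $B,\sigma B,\dots,\sigma^{r-1}B$ partition $M$ up to null sets;
\item $\int_Bf\circ T\,d\mu=\int_Bf\,d\mu$ for all $f\in C(M)$, that is, $B$ is $T$-invariant up to a null set.
\end{itemize}

Let $f\in C(M)$ be $\sigma$-invariant and let $\e>0$. We claim that every model lies in the closure of $\{U_f<\e\}$. By \eqref{cont} we may assume that $\alpha$ is rational. Apply Lemma \ref{turn} with $\psi=f\circ H$, taking first $\eta$ small and then $j$ large, and put $H'=Hg_j$. Then $H'$ commutes with $\sigma$, the set $H'(N)$ is as close to $H(N)$ as we wish, and $H'\phi^\alpha H'^{-1}=H\phi^\alpha H^{-1}$. By Lemmas \ref{turn}(b) and \ref{ue}(b), we have $U_f(H'\phi^{\alpha'}H'^{-1})<\e$ for every irrational $\alpha'$. Letting $\alpha'\to\alpha$ and using \eqref{cont} proves the claim.

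Lemma \ref{baire} now gives $(T,B)\in X$ with $U_f(T)=0$ for a dense set of $\sigma$-invariant continuous functions $f$. By Lemma \ref{ue}(a), every $T$-invariant probability measure $\nu$ agrees with $\mu$ on all $\sigma$-invariant continuous functions. In other words,
\begin{equation}\label{avg}
\frac1r\sum_{i=0}^{r-1}\sigma^i_*\nu=\mu .
\end{equation}

\subsection{The ergodic measures and minimality}

Let $\mu_i=r\mu|_{\sigma^iB}$ for $0\le i<r$. These are $r$ distinct, absolutely continuous, $T$-invariant probability measures. Let $\nu$ be any ergodic invariant probability measure. By \eqref{avg} we have $\nu\le r\mu$. Hence the sets $\sigma^iB$ are invariant and partition $M$ up to $\nu$-null sets, and one of them has full $\nu$-measure. For this $i$ we get $\nu\le\mu_i$, and so $\nu=\mu_i$. At least one ergodic measure exists, and $\sigma$ commutes with $T$ and permutes the $\mu_i$ cyclically. Therefore the ergodic measures are exactly $\mu_0,\dots,\mu_{r-1}$.

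Finally, let $C\subset M$ be a minimal set of $T$. It carries an invariant probability measure, so by \eqref{avg} the closed set $\bigcup_i\sigma^iC$ has full Lebesgue measure and equals $M$. The sets $\sigma^iC$ are minimal, so any two of them are equal or disjoint. Since $M$ is connected, $C=M$. Thus $T$ is minimal, and Theorem \ref{D} is proved.\qed

\section{Further questions}

When $d>h$, every ergodic translation $R_\beta$ of $\T^h$ is realized in $\Diff^\omega_\infty(\T^d,\mu)$. To see this, realize $R_{\beta_1}$ on $\T^{d-h+1}$ by Theorem \ref{B} and take the product with $R_{(\beta_2,\dots,\beta_h)}$. We do not know whether every ergodic translation can be realized when $d<h$, for instance every ergodic translation of $\T^3$ on $\T^2$.

Our treatment of Diophantine angles depends on conjugations that are not homotopic to the identity. It leaves open whether a Diophantine rotation can be realized on the disc or the sphere.

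\end{document}
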